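# The determination of Gauss sums of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gauss determined the sign of the quadratic Gauss sum, and in 1979 Matthews determined the cubic and quartic sums. We prove a formula of this kind for every prime-power order $n$; all other orders reduce to these through Jacobi sums. The Gauss sum is expressed by principal $n$-th roots, power residue symbols, and a root of unity congruent to the product of the lattice points in an explicit union of parallelepipeds. For each $n$, the formula covers all primes once finitely many values are given. For $n=5$ it needs no such values and covers every prime $p\equiv1 \pmod 5$ above $5152$.

## 1. Introduction

Put $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$, $\zeta=\mathbf e(1/n)$, $K=\mathbb Q(\zeta)$ and $O=\mathbb Z[\zeta]$. For a prime $\mathfrak p\nmid n$ of $O$ above $p$, let $\chi_{\mathfrak p}(y)\equiv y^{(N\mathfrak p-1)/n}$ be the $n$-th power residue symbol, and put $\psi_{\mathfrak p}(y)=\mathbf e(\operatorname{tr}(y)/p)$ on $O/\mathfrak p$. The Gauss sum is
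$$g(\mathfrak p)=\sum_{y\in (O/\mathfrak p)^\times}\chi_{\mathfrak p}(y)\psi_{\mathfrak p}(y).$$
Its $n$-th power is classically known. The problem of the *determination* of Gauss sums is to say which $n$-th root $g(\mathfrak p)$ is; see [BE] for a survey.

### 1.1. Previous results

Gauss solved the case $n=2$. For $n=3$, Cassels [C] conjectured and Matthews [M1] proved that
$$g((\varpi))=p^{1/3}\,\varpi\prod_{s\in S}\wp(s\theta/\varpi).$$
Here $\varpi\equiv-1\pmod 3$ has norm $p$, the function $\wp$ satisfies $\wp'^2=4\wp^3-1$ and has real period $\theta$, and $S$ is a set of representatives of $(O/\varpi)^\times/\langle\zeta\rangle$ with product $-1$.

For $n=4$, Matthews [M2] proved an elliptic formula and an elementary formula conjectured by Loxton [L]. The elementary one involves a principal square root, a Jacobi symbol, and the fourth root of unity congruent to $\left(\frac{p-1}2\right)!$ modulo $\mathfrak p$. Ito [I] related the cubic sum to an elementary product.

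Attempts to go further have used abelian varieties. Grant generalized Eisenstein's product formula to genus two and gave geometric proofs of reciprocity laws [G1, G2]. Ônishi [O] generalized the Frobenius–Stickelberger and Kiepert determinants to genus two, citing the formulas in Matthews' proofs as his motivation.

Exact values are also known for special families, such as the semiprimitive and index two cases [BEW, YX]. The distribution of the arguments has been studied extensively [HP, P, DR], but this does not determine individual sums. To my knowledge, no counterpart of the theorems of Gauss and Matthews was known for any prime power $n\ge5$.

### 1.2. The formula

The identity $g(\chi\chi')=g(\chi)g(\chi')/J(\chi,\chi')$ and the Davenport–Hasse lifting theorem reduce every Gauss sum over a finite field to Jacobi sums and to sums $g(\mathfrak p)$ of prime-power order. No root is extracted in this reduction. So from now on **$n>1$ is a power of a prime $\ell$**.

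Put $\lambda=1-\mathbf e(1/\ell)$. The letter $t$ runs over $(\mathbb Z/n)^\times$, with inverse $t^*$, and $\sigma_t\zeta=\zeta^t$. Braces denote fractional parts, and
$$\alpha_t=\{-t^*/n\}.$$

Let $\mathfrak q$ be either $O$ or a prime different from $\mathfrak p$, with residue characteristic $q\ne\ell$. Call a generator $\beta$ of $\mathfrak p\mathfrak q^{-1}$ **admissible** if

- $K=\mathbb Q(\beta)$, and $\operatorname{Re}\sigma_t\beta>1$ for all $t$;
- $\beta\equiv\zeta^\nu\pmod{\lambda^2}$ for some $\nu\in\mathbb Z/n$, where $\nu=0$ unless $n$ is prime.

Let $G=\langle\tau\rangle$ be cyclic of order $n$, let $H$ be its subgroup of order $\ell$, and put $R=\mathbb Z[G]$. Identify $G$ with $\mathbb Z/n$, and $\mathbb R[G]$ with $\mathbb R^n$ through the basis $\tau^i$. Put $\mathbf 1=\sum\tau^i$, and write $m(\zeta)$ for the value of $m$ at $\tau=\zeta$.

Let $V\subset\mathbb R[G]$ consist of the vectors whose coordinates sum to zero on each coset of $H$. There is a unique $\gamma\in V\cap\mathbb Q[G]$ with $\gamma(\zeta)=\beta-1$. Put
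$$\Lambda=R+\gamma R .$$
If $\mathfrak q=O$, this is just $\mathbb Z^n$.

Call $I\subset\mathbb Z/n$ **independent** if it contains no coset of $H$. For prime $n$ this means that $I$ is a proper subset. For independent $I$, define
$$\Pi_I=\Big\{\sum_{i\notin I}r_i\tau^i-\sum_{i\in I}s_i\tau^i\gamma\ :\ 0\le r_i<1,\ 0<s_i\le1\Big\},\qquad T_I=\Lambda\cap(\Pi_I-\eta\mathbf 1).$$
The finite sets $T_I$ do not depend on $\eta$ once $\eta>0$ is small enough, and we take such an $\eta$.

Choose representatives $\mathcal I$ for the nonempty independent sets modulo translation. Choose representatives $S_0$ for the $G$-orbits in $T_\emptyset\setminus\{0\}$; this set is empty if $\mathfrak q=O$. Put
$$S=S_0\cup\bigcup_{I\in\mathcal I}T_I,\qquad S'=S_0\cup\bigcup_{I\in\mathcal I}T_{-I}.$$
We shall see that $m\mapsto m(\zeta)$ maps each of $S$ and $S'$ bijectively onto a set of representatives of $(O/\mathfrak p)^\times/\langle\zeta\rangle$. Wilson's theorem then gives $n$-th roots of unity $w,w_0$ such that
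$$w\equiv\prod_{m\in S}m(\zeta)\prod_{m\in S'}m(\zeta)\pmod{\mathfrak p},\qquad w_0\equiv\prod_{m\in S_0}\big(m(\zeta)/\beta\big)^2\pmod{\mathfrak q}.$$

**Theorem 1.** *Let $\beta$ be admissible. Then, with principal values of all powers,*
$$\boxed{\,g(\mathfrak p)=A\cdot w\cdot\chi_{\mathfrak p}\Big(\frac{p}{n^2\beta}\Big)\cdot\mathbf e\Big(-\sum_t\alpha_t\Big\{\frac{\nu t}{n}\Big\}\Big)\cdot\prod_t(\sigma_t\beta)^{\alpha_t}\,}$$
*where $A=-1$ if $\mathfrak q=O$, and $A=g(\mathfrak q)\big/\big(w_0\,\chi_{\mathfrak q}(-q\beta/n^2)\big)$ otherwise.*

**Corollary 2 (quintic Gauss sums).** *Let $n=5$, $p\equiv1\pmod5$ and $p>5152$. Every prime $\mathfrak p\mid p$ has an admissible generator $\beta$, and*
$$g(\mathfrak p)=-w\,\chi_{\mathfrak p}\Big(\frac p{25\beta}\Big)\,\mathbf e\Big(\frac{k_\nu}{25}\Big)\,\beta^{4/5}(\sigma_2\beta)^{2/5}(\sigma_3\beta)^{3/5}(\sigma_4\beta)^{1/5},$$
*where $k_\nu=0,4,3,-3,-4$ for $\nu=0,1,2,3,4$.*

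**Corollary 3 (all primes).** *For each prime power $n>2$ there is a finite set $\mathcal Q$ of primes with the following property. For every prime $\mathfrak p\nmid n$ outside $\mathcal Q$, some $\mathfrak p\mathfrak q^{-1}$ with $\mathfrak q\in\mathcal Q$ has an admissible generator. Moreover, repeated use of Theorem 1 determines every $g(\mathfrak p)$ from one value in each non-principal ray class modulo $\lambda^2$.*

The root of unity $w$ is defined by multiplication in $O/\mathfrak p$, with no reference to the additive character. It plays the role of $\left(\frac{p-1}2\right)!$ in Matthews' quartic formula. Like his formulas, ours involves a long product and is not a fast algorithm. It generalizes the elementary form of his results; we do not obtain a product of values of abelian functions.

### 1.3. Examples

For $n=2$ and $\beta=p$ we have $w=(-1)^{(p+1)/2}$, and Theorem 1 is Gauss's theorem. For $n=3$, every prime of degree one not dividing $3$ has an admissible generator: take $\beta\equiv1\pmod\lambda$ with $|\arg\beta|\le\pi/3$.

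For $n=5$ and $\beta=2-\zeta$ we have $p=31$ and $\gamma=1-\tau$. Each $T_I$ is a single point, with residue $\sum_{i\in I}2^i$. Thus
$$S\equiv\{\pm1,\pm3,\pm5\},\qquad S'\equiv\{\pm1,\pm17,\pm9\},\qquad w=1.$$
In each row below, the formula and direct summation give the same argument.

| $n$ | $\beta$ | $p$ | $\nu$ | $w$ | $\chi_{\mathfrak p}(p/n^2\beta)$ | $\arg g(\mathfrak p)$ |
|---|---|---|---|---|---|---|
| 3 | $2-\zeta$ | 7 | 2 | $1$ | $1$ | $-26.37^\circ$ |
| 3 | $1-3\zeta$ | 13 | 0 | $\zeta^2$ | $\zeta^2$ | $-75.37^\circ$ |
| 4 | $5+4\zeta$ | 41 | 0 | $\zeta^3$ | $1$ | $109.33^\circ$ |
| 5 | $2-\zeta$ | 31 | 4 | $1$ | $\zeta^4$ | $35.15^\circ$ |

### 1.4. Method

The Gauss sum is essentially a ratio of two determinants of the finite Fourier transform (§2). This idea goes back to Schur's proof for $n=2$. The Fourier matrix is a matrix of values of functions at division points of an algebraic torus.

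We deform both the points and the functions so that the matrix stays unitary (§§3–4). At the end of the deformation the matrix splits into blocks, whose contributions to the ratio cancel except for the block belonging to $\mathfrak q$ (§5). Along the way the ratio is determined by its zeros and poles, as in proofs of the Frobenius–Stickelberger formula (§6).

Polyhedral sets of representatives appear in the proofs of power reciprocity by Kubota and Hill [H]. Tiles indexed by minors appear in [Mc, DM]. The labelling of solutions in §4 is modelled on Yang and Yang's treatment of the Bethe equations. No results from these works are needed below.

## 2. Preliminaries

### 2.1. The lattices

For $m=\sum m_i\tau^i$ write $|m|=\sum m_i$, $\bar m=\sum m_i\tau^{-i}$ and $[m]_0=m_0$. For the standard inner product, $\langle\bar m,m'\rangle=[mm']_0$, and the transpose of multiplication by $\gamma$ is multiplication by $\bar\gamma$.

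The space $V^\perp$ consists of the vectors that are constant on cosets of $H$. Multiplication by $\gamma$ is a normal operator. It kills $V^\perp$ and has eigenvalues $\sigma_t\beta-1$ on $V\otimes\mathbb C$. Hence
$$\langle v,\gamma v\rangle=\langle v,\bar\gamma v\rangle>0\qquad\text{for }v\notin V^\perp.\tag{1}$$
So its principal minor $d_I$ is positive if $I$ is independent, and zero otherwise. Also $d_{-I}=d_I$. Every nontrivial subgroup of $G$ contains $H$, so $G$ permutes the nonempty independent sets freely.

Put $L_0=R\cap V$ and $L=\Lambda\cap V=L_0+\gamma R$. Evaluation at $\zeta$ identifies $L_0$ with $\lambda O$, and $L$ with $\lambda O+(\beta-1)O=\lambda\mathfrak q^{-1}$. We have
$$\Lambda=R+L=(1+\gamma)R+L,\qquad R\cap L=L_0,\qquad(1+\gamma)R\cap L=(1+\gamma)L_0.$$
It follows that there are isomorphisms
$$\Lambda/(1+\gamma)R\cong O/\mathfrak p,\ \ m\mapsto m(\zeta);\qquad\Lambda/R\cong O/\mathfrak q,\ \ m\mapsto m(\zeta)/\beta.\tag{2}$$

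The set $T_I$ represents $\Lambda$ modulo the lattice spanned by the edges of $\Pi_I$. Hence $\#T_I=[\Lambda:R]\,d_I$, and
$$\sum_I\#T_I=[\Lambda:R]\det(1+\gamma)=N,\qquad\text{where }N:=N\mathfrak p.\tag{3}$$

Fix $\eta\in(0,1/n)$, small enough for the definition of $T_I$ and such that $\mathbf e(\eta)$ is transcendental. Elements of $\Lambda$ have integral coordinate sums on each coset of $H$, whereas $\ell\eta\notin\mathbb Z$. Consequently:

> $(*)$ If $r\in\Lambda+\eta\mathbf 1+V$, then every coset of $H$ contains an index $i$ with $r_i\notin\mathbb Z$.

We also need a way to recognize additive characters. If $y\in R+V$ satisfies $py\in R$ and $y(\zeta)\in\mathfrak p^{-1}$, then
$$\mathbf e([y]_0)=\psi_{\mathfrak p}\big(p\,y(\zeta)/n\big).\tag{4}$$
Indeed, $n[y]_0$ is the sum of the values of $y$ at all $n$-th roots of unity, and the imprimitive roots contribute an integer. So $np[y]_0\equiv\operatorname{Tr}_{K/\mathbb Q}(p\,y(\zeta))\pmod p$. Since $p\,y(\zeta)$ lies in every other prime above $p$, this trace reduces to the trace from $O/\mathfrak p$. The same statement holds for $\mathfrak q$.

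### 2.2. A ratio of determinants

Let $X,Y$ be finite $G$-sets, each having one fixed point and otherwise only free orbits. A *transversal* is a set of representatives of the free orbits. Let $U=(U_{x,y})$ be an invertible matrix with $U_{\tau x,\tau y}=U_{x,y}$. Given ordered transversals $X_0,Y_0$, put
$$\Delta_1=\det\Big(\sum_{k\bmod n}\zeta^kU_{x,\tau^ky}\Big)_{x\in X_0,\,y\in Y_0},\qquad\Delta_0=\det\Big(\sum_{y'\in Gy}U_{x,y'}\Big)_{x,y},\qquad\Theta(U)=\frac{\Delta_1}{\Delta_0}.$$
In $\Delta_0$, each index runs over the fixed point followed by the transversal.

These are the determinants of $U$ on the functions satisfying $f\circ\tau=\zeta f$ and on the invariant functions, respectively. In particular they are nonzero. The following properties are immediate.

**(a)** $\Theta$ does not depend on the orderings. Replacing $x\in X_0$ by $\tau x$ multiplies it by $\zeta$. Replacing $y\in Y_0$ by $\tau y$ multiplies it by $\zeta^{-1}$.

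**(b)** $\Theta(UU')=\Theta(U)\Theta(U')$, if the same transversal is used for the middle index.

**(c)** Scaling all rows, or all columns, of one free orbit by a common factor leaves $\Theta$ unchanged. Scaling the fixed row or column divides $\Theta$ by the factor.

**(d)** Suppose $U$ is the direct sum of an equivariant matrix $U'$ and blocks permuted freely by $G$. If the transversals select one whole block from each orbit of blocks, then $\Theta(U)=\Theta(U')$.

**Lemma 4.** *Let $X=Y=O/\mathfrak p$, with $\tau$ acting by $\zeta^{-1}$ on $X$ and by $\zeta$ on $Y$. Let $U_{x,y}=\psi_{\mathfrak p}(Cxy)$ with $C\neq0$. Then $\prod_{X_0}x\prod_{Y_0}y$ is the residue of an $n$-th root of unity $w$, and*
$$\Theta(U)=-\frac{g(\mathfrak p)}{N\,w\,\chi_{\mathfrak p}(-C/n)}.$$

*Proof.* Put $f=(N-1)/n$. By Wilson's theorem, the product over any transversal has $n$-th power $-(-1)^{(n-1)f}$. This proves the first claim.

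For a multiplicative character $\rho$, put $g(\rho)=\sum_{y\ne0}\rho(y)\psi_{\mathfrak p}(y)$, so that $g(1)=-1$. Choose $\rho$ with $\rho(\zeta\bmod\mathfrak p)=\zeta$. Then $\rho^f=\chi_{\mathfrak p}$. Let $\mu$ run over the $f$ characters trivial on $\zeta$. We have
$$\sum_{y\in Y_0}\Big(\sum_k\zeta^k\psi_{\mathfrak p}(C\zeta^kxy)\Big)\rho\mu(y)=\overline{\rho\mu}(Cx)\,g(\rho\mu).$$
Taking determinants gives
$$\Delta_1=D_0\,w^{-1}\bar\chi_{\mathfrak p}(C)\prod_\mu g(\rho\mu),\qquad D_0=\frac{\det(\bar\mu(Cx))_{x,\mu}}{\det(\mu(y))_{y,\mu}}.$$

In $\Delta_0$, subtract $n$ times the first column from the other columns. The first row becomes $(1,0,\dots,0)$, and the remaining block has entries $\sum_k(\psi_{\mathfrak p}(C\zeta^kxy)-1)$. The same calculation applies to this block with $\rho=1$, except that the factor for $\mu=1$ is $-N=Ng(1)$. Thus $\Delta_0=ND_0\prod_\mu g(\mu)$.

The Hasse–Davenport product formula [BEW, Ch. 11] states that
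$$\prod_\mu g(\rho\mu)=-\rho(f)^{-f}g(\rho^f)\prod_\mu g(\mu).$$
Since $f\equiv-1/n\pmod p$, the lemma follows. ∎

## 3. A deformation of the division equations

Put $c=-\mathbf e(-\eta)$. For a parameter $a\ne\pm1$, put
$$P(z)=z+a\bar c,\qquad Q(z)=1+acz,\qquad\kappa=1-a^2.$$
The parameter may lie in any field containing $\mathbb C$. For a character $x$ of $\Lambda$ with values in that field, write $x^m$ for its value at $m$. Put $x_i=x^{\tau^i}$ and $z_i=x^{-\tau^i\gamma}$. Let $Z_a$ be the set of characters satisfying
$$x_i\,Q(z_i)=P(z_i)\qquad(i\in\mathbb Z/n).\tag{5}$$

The group $G$ acts on $Z_a$ by $(\tau x)^{\tau m}=x^m$. The set $Z_0$ is the character group of $\Lambda/(1+\gamma)R$.

The polynomials $P$ and $Q$ have no common zero, so $P(z_i)Q(z_i)\ne0$ on $Z_a$. Since $\Lambda=R+L$, a solution is determined by its restriction to $L$.

For $\delta\in-\eta\mathbf 1+V$, let $F^\delta(x)$ be the row vector with entries
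$$\frac{x^m}{\prod_{i\in I}Q(z_i)},\qquad I\text{ independent},\quad m\in\Lambda\cap(\delta+\Pi_I).$$
Put $F=F^{-\eta\mathbf 1}$. It has $N$ entries by (3), and its entry at $(\emptyset,0)$ is $1$. For $0\le a<1$, let $D$ denote the diagonal matrix with entry $\kappa^{\#I/2}$ at $(I,m)$.

**Lemma 5 (sliding the tile).** *For each $v\in L$ there is $M_v\in GL_N(\mathbb C[a,\kappa^{-1}])$ such that*
$$x^vF(x)=F(x)M_v\qquad\text{for all }x\in Z_a,$$
*and such that $D^{-1}M_vD$ is unitary for $0\le a<1$.*

*Proof.* Call $\delta,\delta'$ equivalent if $F^{\delta'}=F^\delta M$ on $Z_a$, where $M$ is invertible over $\mathbb C[a,\kappa^{-1}]$ and $D^{-1}MD$ is unitary for $0\le a<1$. This is an equivalence relation. We have $F^{\delta+v}=x^vF^\delta$, and $-\eta\mathbf 1+V$ is connected. So it suffices to show that each $\delta$ is equivalent to all nearby $\delta'$.

*Grouping the points.* Consider the pairs $(I,m)$ with $m\in\Lambda$ in the closure of $\delta+\Pi_I$. They include all indices of $F^{\delta'}$ when $\delta'$ is close to $\delta$. Write $m=\delta+r-\gamma s$, with $r$ supported off $I$ and $s$ supported on $I$. Group the pairs according to the vectors $r^\circ,s^\circ$ of fractional parts of $r,s$.

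Fix one group, and put
$$m^\circ=\delta+r^\circ-\gamma s^\circ\in\Lambda,\qquad I^\circ=\operatorname{supp}s^\circ,\qquad J=\{i:r_i^\circ=s_i^\circ=0\}.$$
By $(*)$, the set $I^\circ\cup J$ is independent. The members of the group therefore correspond to a choice of $E\subset J$, giving $I=I^\circ\cup E$, together with a choice of coordinate $0$ or $1$ for each $i\in J$.

For each $E$, exactly one member of the group is an index of $F^{\delta'}$. To identify it, write
$$\delta-\delta'=\sum_{i\notin I}\theta_i^E\tau^i-\sum_{i\in I}\theta^E_i\tau^i\gamma.$$
By (5), its entry is the common factor $x^{m^\circ}/\prod_{i\in I^\circ\cup J}Q(z_i)$ times $\prod_{i\in J}f_i^E(z_i)$, where
$$f_i^E=\begin{cases}Q&\text{if }i\notin E,\ \theta_i^E\ge0,\\ P&\text{if }i\notin E,\ \theta_i^E<0,\\ 1&\text{if }i\in E,\ \theta_i^E>0,\\ z&\text{if }i\in E,\ \theta_i^E\le0.\end{cases}$$
For $\delta'=\delta$ these products form the tensor basis built from $\{Q,z\}$. We have
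$$P=a\bar c\,Q+\kappa z,\qquad1=Q-ac\,z.\tag{6}$$
Expanding by (6) gives $F^{\delta'}=F^\delta M$, for a square matrix $M$ over $\mathbb C[a]$.

*Unitarity.* Let $0\le a<1$. Give the linear polynomials the Hermitian product for which $\{Q,\sqrt\kappa\,z\}$ is orthonormal. By (6), $\{P,\sqrt\kappa\}$ is orthonormal too. So the tensors $\kappa^{\#E/2}\bigotimes_{i\in J}f_i^E$ have norm one.

We claim that for $E\ne E'$, some pair $\{f_i^E,f_i^{E'}\}$ equals $\{Q,z\}$ or $\{P,1\}$. The argument is the usual sign argument for linear complementarity problems.

Suppose the claim fails. Then for every $i$ in the symmetric difference $E\triangle E'$, the pair is $\{Q,1\}$ or $\{P,z\}$. Hence $\theta_i^E\theta_i^{E'}\ge0$, and the two factors are not both zero. Write the two expansions of $\delta-\delta'$ as $r-\gamma s=r'-\gamma s'$. Then
$$\langle s-s',\gamma(s-s')\rangle=\langle s-s',r-r'\rangle=-\sum_{i\in E\triangle E'}\theta_i^E\theta_i^{E'}\le0.$$
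The vector $s-s'$ has independent support, so (1) gives $s=s'$ and then $r=r'$. This forces $\theta_i^E=\theta_i^{E'}=0$ on $E\triangle E'$, a contradiction.

The tensors are therefore orthonormal, and $D^{-1}MD$ is unitary. Finally, $M^{-1}=D^2M^*D^{-2}$ for $0\le a<1$, which shows that $M^{-1}$ has entries in $\mathbb C[a,\kappa^{-1}]$. ∎

The nonzero vectors $F(x)$, for $x\in Z_a$, are simultaneous eigenvectors belonging to distinct characters of $L$. They are thus linearly independent. Hence, over any field containing $\mathbb C$,
$$\#Z_a\le N\qquad(a\ne\pm1).\tag{7}$$
For $0\le a<1$, the vectors $F(x)D$ are pairwise orthogonal.

## 4. A path of unitary matrices

Let $0\le a<1$. On the unit circle we have $(P/Q)(\mathbf e(u))=\mathbf e(\varphi_a(u))$, where
$$\varphi_a(u)=u-\tfrac1\pi\arg\big(1+ac\,\mathbf e(u)\big).$$
This function satisfies $\varphi_a(u+1)=\varphi_a(u)+1$ and $\varphi_a'=\kappa/|Q|^2>0$. Apply it coordinatewise, and for $m'\in\Lambda$ consider the equation
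$$u+\bar\gamma\,\varphi_a(u)=-\overline{m'},\qquad u\in\mathbb R^n.\tag{8}$$

The left side has Jacobian determinant $\sum_Id_I\prod_{i\in I}\varphi_a'(u_i)>0$. It differs from the invertible linear map $u\mapsto(1+\bar\gamma)u$ by a function bounded uniformly in $u$ and $a$. It is therefore a proper local diffeomorphism of $\mathbb R^n$, hence a diffeomorphism. So (8) has a unique solution, which is bounded and real analytic in $a\in[0,1)$.

Define a character $x=x(m',a)$ by
$$x^{r-\gamma s}=\mathbf e\big(\langle\varphi_a(u),r\rangle+\langle u,s\rangle\big)\qquad(r,s\in R).\tag{9}$$
This is well defined: if $r=\gamma s$, the argument of $\mathbf e$ is $-[m's]_0$, and $m's\in R$. We have $z_i=\mathbf e(u_i)$ and $x_i=\mathbf e(\varphi_a(u_i))$, so $x\in Z_a$.

Two labels $m'$ give the same character exactly when the vectors $u$ agree modulo $R$, that is, when the labels agree modulo $(1+\gamma)R$. We thus obtain $N$ distinct solutions, which by (7) are all of $Z_a$. Moreover,
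$$\tau\,x(m',a)=x(\tau^{-1}m',a).$$
The fixed solution $o=x(0,a)$ has $u=0$ and is trivial on $L$.

The matrix with rows $F(x)$, $x\in Z_a$, is square and invertible. At $a=0$ its column $(I,m)$ depends only on $m$ modulo $(1+\gamma)R$. Hence the $T_I$ are disjoint, and **$T=\bigcup T_I$ is a system of representatives of $\Lambda/(1+\gamma)R$.** Since $\tau T_I=T_{I+1}$, this proves the assertion about $S$ and $S'$ in §1.2.

Index both rows and columns by $T$, and define
$$\Theta(a)=\Theta\Big(\big(F_m(x(m',a))\big)_{m',m\in T}\Big),$$
using the transversal $S'$ for the rows and $S$ for the columns. Let $U(a)$ be the unitary matrix obtained by normalizing the rows $F(x(m',a))D$. By (c), $\Theta(U(a))$ is a positive multiple of $\Theta(a)$.

At $a=0$ and for $m,m'\in R$, equations (8), (9) and (4) give
$$x(m',0)^m=\mathbf e\Big(-\Big[\frac{mm'}{1+\gamma}\Big]_0\Big)=\psi_{\mathfrak p}\Big(-\frac p{n\beta}\,m(\zeta)m'(\zeta)\Big).$$
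Since $R$ maps onto $\Lambda/(1+\gamma)R$, the outer terms agree for all $m,m'\in\Lambda$. Lemma 4 now gives
$$\Theta(0)=-\frac{g(\mathfrak p)}{N\,w\,\chi_{\mathfrak p}(p/(n^2\beta))}.\tag{10}$$

## 5. The end of the path

**Proposition 6.** *As $a\to1^-$, we have $\Theta(a)/|\Theta(a)|\to-A/|A|$.*

*Proof.* **Step 1: limits of the solutions.** Use the coordinates $u=\eta-r$ and $\varphi=\eta-\frac12+s$ for the graph of $\varphi_a$. For $0<r<1$ we have $\varphi_a(\eta-r)\to\eta-\frac12$.

By monotonicity and periodicity, all limit points of these graphs lie on a staircase. It consists of the segments $[0,1]\times\{0\}$ and $\{0\}\times[0,1]$ and their translates by $\mathbb Z(-1,1)$. Any two of its points satisfy $(r-r')(s-s')\le0$.

Let $m'\in T_{-I}$. Then
$$\overline{m'}+\eta\mathbf 1=r-\bar\gamma s,$$
where $r_i\in[0,1)$ and $s_i=0$ for $i\notin I$, while $r_i=0$ and $s_i\in(0,1]$ for $i\in I$. Each $(r_i,s_i)$ lies on the staircase.

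In the new coordinates, (8) reads $r(a)-\bar\gamma s(a)=r-\bar\gamma s$. Any limit point $(r',s')$ of the bounded family $(r(a),s(a))$ therefore satisfies
$$r'-r=\bar\gamma(s'-s),\qquad\langle r'-r,s'-s\rangle\le0.$$
By (1), $s'-s\in V^\perp$, and hence $r'=r$. By $(*)$, each coset of $H$ contains an $i$ with $0<r_i<1$, and there $s_i'=s_i=0$. So $s'=s$.

Thus $x(m',a)^m\to\bar c^{\,|m|}y^m$ for a character $y$ of $\Lambda$ with
$$y^{\tau^i}=\mathbf e(s_i),\qquad y^{-\tau^i\gamma}=\mathbf e(\eta-r_i).$$
For independent $J$, put
$$Y_J=\{y:\ y^{\tau^i}=1\text{ for }i\notin J,\quad y^{-\tau^i\gamma}=\mathbf e(\eta)\text{ for }i\in J\}.$$
These characters are prescribed on the edges of $\Pi_J$, so $\#Y_J=\#T_J=\#T_{-J}$. The limit map $T_{-I}\to Y_I$ is injective, because $I$ and $y$ determine $r$ and $s$. Hence it is bijective.

We relabel the rows equivariantly by the pairs $(I,y)$ with $y\in Y_I$. The row transversal then consists of the labels from $S_0$ and the sets $Y_I$ with $I\in\mathcal I$.

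**Step 2: limits of the rows.** Fix a row $(I,y)$ and put $b_i=\sqrt\kappa/Q(z_i)$. On the columns $m\in T_J$, this row of $U(a)$ has entries $\mu_Jx^m$. Here $\mu_J$ is a positive factor independent of $J$ times $\prod_{i\in J}b_i$, and $|\mu_J|\le1$.

Put $I_-=\{i:s_i\notin\mathbb Z\}$ and $I_+=\{i:r_i=0\}$. Then $I_-\subset I_+$, and $I_+$ is independent by $(*)$. Moreover $y\in Y_J$ exactly when $I_-\subset J\subset I_+$.

- If $i\notin I_+$, then $Q(z_i)\to1-\mathbf e(-r_i)\neq0$, so $b_i\to0$.
- If $i\in I_-$, then (5) and (6) give $|b_i|=|x_i-a\bar c|/\sqrt\kappa\to\infty$.

Comparing $\mu_J$ with $\mu_{J'}$, where $J'=(J\cap I_+)\cup I_-$, we see that $\mu_J\to0$ unless $y\in Y_J$.

**Step 3: factorization.** By Step 2, every limit point of $U(a)$ is a product $WB$ of equivariant square matrices of the following form.

- $B$ is block diagonal, with blocks $B_J=(\bar c^{\,|m|}y^m)_{y\in Y_J,\,m\in T_J}$.
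- The entry of $W$ at $((I,y),(J,y'))$ vanishes unless $y=y'$.

Both are invertible, because $WB$ is unitary.

Suppose that some $y\in Y_I$ is fixed by $H$. Each coset of $H$ contains an index outside $I$, so $y^{\tau^i}=1$ for all $i$. Then $y$ is an $H$-fixed character of $\Lambda/R\cong O/\mathfrak q$, and hence $y=1$. The trivial character occurs only in $Y_\emptyset$.

Thus $W$ is the direct sum of a positive $1\times1$ block and blocks, indexed by the characters $y\neq1$, that $G$ permutes freely. The same transversal is used for its rows and columns, so by (a) the value $\Theta(W)$ does not depend on that transversal. By (d), $\Theta(W)>0$. Also by (d), $\Theta(B)=\Theta(B_\emptyset)$.

If $\mathfrak q=O$, then $\Theta(B_\emptyset)=1=-A$. Otherwise, let $m'\in T_\emptyset$. Its limiting values are $u=-\overline{m'}$ and $\varphi=(\eta-\frac12)\mathbf 1$. For $m=r-\gamma s$ with $r,s\in R$, we have $m(\zeta)/\beta\equiv-s(\zeta)\pmod{\mathfrak q}$. So (9) and (4) give
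$$y^m=\mathbf e(-[m's]_0)=\psi_{\mathfrak q}\Big(\frac{q\beta}n\cdot\frac{m'(\zeta)}\beta\cdot\frac{m(\zeta)}\beta\Big).$$
The factors $\bar c^{\,|m|}$ do not affect $\Theta$, by (c). Lemma 4 for $\mathfrak q$ yields $\Theta(B_\emptyset)=-A/N\mathfrak q$.

So $\Theta$ is a positive multiple of $-A$ at every limit point of $U(a)$. Since the unitary group is compact, the proposition follows. ∎

## 6. Zeros and poles

Put $\omega_t=\zeta^{-\nu t}$, and
$$b(a)=\frac{1-a^2}{(1+ac)(1+a\bar c)},\qquad j_t(a)=1+b(a)(\sigma_t\beta-1).$$
For $0\le a\le1$ we have $b(a)\ge0$, so $\operatorname{Re}j_t(a)\ge1$. Also $j_t(0)=\sigma_t\beta$ and $j_t(1)=1$.

The numerator of $j_t$ is $\sigma_t\beta+(c+\bar c)a+(2-\sigma_t\beta)a^2$. Its zeros are simple, because $c+\bar c$ is transcendental. Different $j_t$ have no common zero, because the $\sigma_t\beta$ are distinct.

**Proposition 7.** *There are a constant $C\neq0$ and rational numbers $k_1,\dots,k_4$ such that, for $0\le a<1$ and with principal powers,*
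$$\Theta(a)=C(1-a)^{k_1}(1+a)^{k_2}(1+a\bar c)^{k_3}(1+ac)^{k_4}\prod_tj_t(a)^{\alpha_t-1}\prod_t\Big(\frac{1+a\bar c\,\bar\omega_t}{1+ac\,\omega_t}\Big)^{\alpha_t}.\tag{11}$$

*Proof.* **Step 1: rationality.** For $v\in L$, the analytic function $x(m',a)^v$ is an eigenvalue of $M_v$. Hence our $N$ solutions are algebraic over $\mathbb C(a)$. By (7) they are all the solutions over any extension field.

The Galois group over $\mathbb C(a)$ permutes them and commutes with $G$. By (a), it multiplies $\Theta(a)$ by $n$-th roots of unity. So $\Theta(a)^n\in\mathbb C(a)^\times$.

It suffices to show that the two sides of (11) have the same order at each $a_0\in\mathbb C\setminus\{\pm1,-c,-\bar c\}$. We can then choose the $k_i$ to match the orders at the four remaining points. The quotient of the two sides has constant $n$-th power, so it is constant on $[0,1)$.

**Step 2: localization.** Put $h=a-a_0$ and $\mathfrak o=\mathbb C[[h]]$. Regard the set $Z$ of $N$ solutions as defined over the field of Puiseux series in $h$.

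Let $\mathcal A$ be the $\mathfrak o$-algebra of functions on $Z$ generated by the $x^v$, $v\in L$. Let $\mathcal M$ be the free $\mathfrak o$-module with basis $F_m$, $m\in T$. It contains $F_0=1$. By Lemma 5, $\mathcal M$ is an $\mathcal A$-module, $\mathcal A$ is finite over $\mathfrak o$, and every $x^v$ has order zero.

Each solution therefore has a reduction $\xi\in\operatorname{Hom}(L,\mathbb C^\times)$. Since $\mathfrak o$ is complete, there are corresponding decompositions
$$Z=\bigsqcup Z_\xi,\qquad\mathcal A=\prod\mathcal A_\xi,\qquad\mathcal M=\bigoplus\mathcal M_\xi,$$
in which each $\mathcal A_\xi$ is a complete local ring.

The order of $\Theta$ can be computed with any transversal of $Z$, and any $\mathfrak o$-bases of the two relevant eigenspaces of $\mathcal M$. It is thus a sum of contributions from the $G$-orbits of reductions $\xi$.

A free orbit contributes zero. Indeed, with $Z_\xi$ as transversal, both determinants are the determinant of a basis of $\mathcal M_\xi$ evaluated on $Z_\xi$. Only the $\xi$ fixed by $H$ remain.

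**Step 3: a Vandermonde calculation.** Suppose that $\xi$ is fixed by $G$. Suppose also that $\rho$ is a function on $Z_\xi$ with these properties:

- $\rho(\tau x)=\zeta^s\rho(x)$ for some $s\in(\mathbb Z/n)^\times$;
- $\rho$ maps $Z_\xi\setminus\{o\}$ bijectively onto the roots of positive order of an equation $h=f(\rho^n)$, where $f$ is a nonzero complex power series with $f(0)=0$.

Let $f$ vanish to order $d$. By Weierstrass preparation, these roots are the $nd$ roots of an Eisenstein polynomial over $\mathfrak o$, and each has order $1/(nd)$. So the product of $\rho$ over a transversal has order $1/n$. The algebra $\mathfrak o[\rho]$ has basis $1,\rho,\dots,\rho^{nd-1}$, together with $\rho^{nd}$ if $o\in Z_\xi$.

Let $k\equiv s^*\pmod n$ with $0<k<n$. In each case below, both local determinants are the same Vandermonde determinant in $\rho^n$, multiplied by a power of $\prod\rho$. The table gives these powers and the resulting contribution to the order of $\Theta$.

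| Case | Power in $\Delta_1$ | Power in $\Delta_0$ | Contribution |
|---|---|---|---|
| (i) $\mathcal M_\xi=\mathfrak o[\rho]$, $o\in Z_\xi$ | $k$ | $n$ | $\{s^*/n\}-1$ |
| (ii) $\mathcal M_\xi=\mathfrak o[\rho]$, $o\notin Z_\xi$ | $k$ | $0$ | $\{s^*/n\}$ |
| (iii) $\mathcal M_\xi=\rho^{1-n}\mathfrak o[\rho]$, $o\notin Z_\xi$ | $k-n$ | $0$ | $\{s^*/n\}-1$ |

**Step 4: the reduction $\xi=1$.** Write $x^v=\exp\langle y,v\rangle$ for $v\in L$, where $y$ lies in the scalar extension of $V$ and has coordinates of positive order. Then $z_i=\exp(-(\bar\gamma y)_i)$.

A character of $\Lambda$ is a pair of characters of $R$ and $L$ that agree on $L_0$. So (5) is equivalent to
$$y=\operatorname{pr}_V\Big(\log\frac{P(z_i)Q(1)}{Q(z_i)P(1)}\Big)_i,$$
where $\operatorname{pr}_V$ is the orthogonal projection. This is an equivariant analytic system of the form
$$y+b(a)\bar\gamma y+O(y^2)=0.$$
In the coordinates $y(\zeta^{-t})$, its linear part is diagonal with entries $j_t(a)$. If no $j_t(a_0)$ vanishes, then $Z_1=\{o\}$ and $\mathcal M_1=\mathfrak o$, and the contribution is zero.

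Otherwise exactly one $j_t$ vanishes at $a_0$, and it vanishes simply. Put $\rho=y(\zeta^{-t})$, so that $s=-t$. The implicit function theorem expresses the other coordinates equivariantly as convergent power series in $\rho$ and $h$. By equivariance, the remaining equation has the form
$$\rho\,\big(j_t(a)+\rho^n\Phi(\rho^n,h)\big)=0.$$
Its solutions are $\rho=0$ and $h=f(\rho^n)$, with $f$ convergent and $f(0)=0$. We have $f\ne0$, since otherwise $Z_{a_0}$ would be infinite, contrary to (7).

The function $\rho$ is a power series in finitely many $x^v-1$, so it lies in $\mathcal A_1$. All $x^v$ and $F_m$ are power series in $\rho$ and $h$. Since $1\in\mathcal M_1$, we get $\mathcal M_1=\mathcal A_1=\mathfrak o[\rho]$. Case (i) gives the contribution $\alpha_t-1$.

**Step 5: the other $H$-fixed reductions.** Let $\xi\ne1$ be fixed by $H$, with $Z_\xi\neq\emptyset$. Then $\xi$ is trivial on $\lambda L$. Admissibility gives $\gamma\equiv\nu(\tau-1)\pmod{\lambda L}$. So all $z_i$ reduce to the same value $\omega$, and $\omega=1$ if $\nu=0$.

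If $P(\omega)Q(\omega)\ne0$ at $a_0$, then all $x_i$ reduce to the same nonzero value. In that case $\xi$ is trivial on $L_0+\lambda L=L$, a contradiction. So $P(\omega)Q(\omega)=0$ at $a_0$.

Since $P(1)Q(1)\ne0$ at $a_0$, we must have $\nu\ne0$, and therefore $n$ is prime. The group $L/\lambda L$ has order $n$ and is generated by $\tau-1$. Thus $\xi=\xi_t$ for some $t$, where $\xi_t(\tau-1)=\zeta^t$, and $\omega=\omega_t$. Write $x^v=\xi_t(v)\exp\langle y,v\rangle$, so that $z_i=\omega_t\exp(-(\bar\gamma y)_i)$.

For $m\in T_I$, the integer $|m|$ equals $\sum_{i\notin I}r_i-n\eta$. Hence
$$0\le|m|\le n-1-\#I.\tag{12}$$

*Suppose that $P(\omega_t)=0$ at $a_0$*, that is, $1+a_0\bar c\,\bar\omega_t=0$. The extensions of the above character from $L$ to $\Lambda$ are given by $x_i=\rho\,\zeta^{ti}e^{y_i}$ with $\rho\ne0$. Here $s=-t$. Equation (5) becomes
$$P(z_i)/Q(z_i)=\rho\,\zeta^{ti}e^{y_i}.$$
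At $(\rho,y,h)=0$, its linear part in $(y,h)$ is a nonzero multiple of $-\omega_t\bar\gamma y+\bar ch\mathbf 1$. This is an isomorphism $(V\otimes\mathbb C)\oplus\mathbb C\to\mathbb C^n$.

So $y$ and $h$ are convergent power series in $\rho$. Equivariance gives $h=f(\rho^n)$, and $f\neq0$ by (7). The displayed equation shows that $\rho\in\mathcal A_\xi$, so $\mathcal A_\xi=\mathfrak o[\rho]$. Each $F_m$ is a unit times $\rho^{|m|}$. By (12) we are in case (ii), and the contribution is $\alpha_t$.

*Suppose that $Q(\omega_t)=0$ at $a_0$*, that is, $1+a_0c\,\omega_t=0$. Put $x_i=\rho^{-1}\zeta^{ti}e^{y_i}$, so that $s=t$. The same argument applies to the equations
$$Q(z_i)/P(z_i)=\rho\,\zeta^{-ti}e^{-y_i}.$$
Now $Q(z_i)$ is a unit times $\rho$, so $F_m$ is a unit times $\rho^{-|m|-\#I}$. By (12) the smallest exponent is $1-n$, attained when $\#I=n-1$. Case (iii) gives the contribution $\{t^*/n\}-1=-\alpha_t$.

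The contributions in Steps 4 and 5 add up to the order at $a_0$ of the right side of (11). ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Compare the arguments of (11) at $a=0$ and as $a\to1^-$. We have $\arg(1-\mathbf e(x))=\pi(x-\frac12)$ for $0<x<1$. Moreover,
$$1+\bar c=1-\mathbf e(\eta),\qquad1+\bar c\,\bar\omega_t=1-\mathbf e\big(\eta+\{\nu t/n\}\big).$$
Also $\sum_t\arg\sigma_t\beta=0$. By Proposition 6, it follows that modulo $2\pi$,
$$\arg\Theta(0)-\arg(-A)\equiv\sum_t\alpha_t\arg\sigma_t\beta-2\pi\sum_t\alpha_t\Big\{\frac{\nu t}n\Big\}-k\pi\Big(\eta-\frac12\Big),$$
where $k=k_3-k_4+2\sum_t\alpha_t$ is rational.

By (10), every term except the last is the argument of an algebraic number. Since $\mathbf e(\eta)$ is transcendental, $k=0$. Substituting (10) shows that the two sides of Theorem 1 have the same argument.

They also have the same absolute value. Indeed, $|g(\mathfrak p)|^2=N\mathfrak p$ and $|A|^2=N\mathfrak q$, while $\alpha_t+\alpha_{-t}=1$ gives $\prod_t|\sigma_t\beta|^{2\alpha_t}=N\mathfrak p/N\mathfrak q$. ∎

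**Proof of Corollary 2.** The ring $\mathbb Z[\zeta]$ is principal for $n=5$. The unit $\epsilon=(1+\sqrt5)/2$ is congruent to $3$ modulo $\lambda$, so it generates $(O/\lambda)^\times$. Hence $\mathfrak p$ has a generator $\beta\equiv1\pmod\lambda$. Such a $\beta$ is congruent to some $\zeta^\nu$ modulo $\lambda^2$. It generates $K$ because $p$ splits completely.

We may multiply $\beta$ by powers of $\zeta$ and of $-\epsilon^2$. Measure $(\arg\sigma_1\beta,\arg\sigma_2\beta)$ in units of $\pi/5$. These two units translate it by $(2,4)$ and $(5,5)$, and hence we can translate by $(3,1)$ and $(-1,3)$.

The square with vertices $\pm(1,2),\pm(2,-1)$ is a fundamental domain for the last two translations. So we can arrange that $|\arg\sigma_t\beta|\le2\pi/5$ for all $t$. Multiplying by a power of the totally positive unit $\epsilon^4$, we can also arrange that $|\sigma_t\beta|\ge\epsilon^{-2}p^{1/4}$ for all $t$.

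Since $\cos(2\pi/5)=1/(2\epsilon)$, we obtain
$$\operatorname{Re}\sigma_t\beta\ge\frac{p^{1/4}}{2\epsilon^3}.$$
This exceeds $1$ when $p>16\epsilon^{12}=5151.9\ldots$. Finally, $25\sum_t\alpha_t\{\nu t/5\}$ equals $0,21,22,28,29$ for $\nu=0,1,2,3,4$. ∎

**Proof of Corollary 3.** Let $\mathcal E$ be the group of units congruent to $1$ modulo $\lambda^2$. The group
$$\mathcal X=(K\otimes\mathbb R)^\times/\mathbb R_{>0}\,\mathcal E$$
is connected, and it is compact by Dirichlet's unit theorem.

Fix a ray class modulo $\lambda^2$ and an ideal $\mathfrak c$ in it. Each ideal $\mathfrak a=y\mathfrak c$ of the class, with $y\equiv1\pmod{\lambda^2}$, defines a point $[\mathfrak a]=[y]\in\mathcal X$. By Hecke's equidistribution theorem [La, Ch. XV], every nonempty open subset of $\mathcal X$ contains $[\mathfrak p]$ for infinitely many primes $\mathfrak p$ of the class.

Choose a nonempty open subset $\mathcal U$ of the norm-one subgroup of $(K\otimes\mathbb R)^\times$ on which the $\sigma_t$ take distinct values with real parts greater than $\frac12$. The sets $[\mathfrak q]\,\mathcal U$, with $\mathfrak q$ prime, cover $\mathcal X$. By compactness, finitely many of them do.

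If $[\mathfrak p]\in[\mathfrak q]\,\mathcal U$, then $\mathfrak p\mathfrak q^{-1}$ has a generator
$$\beta\in(N\mathfrak p/N\mathfrak q)^{1/[K:\mathbb Q]}\,\mathcal U,\qquad\beta\equiv1\pmod{\lambda^2}.$$
It is admissible as soon as $N\mathfrak p\ge2^{[K:\mathbb Q]}N\mathfrak q$. Let $\mathcal Q$ consist of the chosen primes $\mathfrak q$ and the finitely many remaining primes, taken over all ray classes. This proves the first assertion.

For the second, let $\mathfrak q,\mathfrak q'$ lie in one class, each being a prime or $O$. If $[\mathfrak q]$ and $[\mathfrak q']$ are sufficiently close, then $[\mathfrak q]\,\mathcal U\cap[\mathfrak q']\,\mathcal U$ is open and nonempty. It therefore contains $[\mathfrak p]$ for arbitrarily large primes $\mathfrak p$, and Theorem 1 links both $\mathfrak q$ and $\mathfrak q'$ to such a prime.

Since $\mathcal X$ is connected and the primes are dense in it, a finite chain of these links joins any two primes of the class. In the principal class, such a chain joins every prime to $O$. ∎
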